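\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}
\usepackage[ruled,algo2e]{algorithm2e}
\setlist[enumerate]{nosep,topsep=0.3em,label=(\roman*)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\OPT{\mathrm{OPT}}
\newcommand\E{\mathbb{E}}
\DeclareMathOperator{\reg}{reg}

\title{Path TSP with Many Paths is Hard to Approximate within $1.439$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Ordered TSP, and hence Path TSP with an unbounded number of paths, is NP-hard to approximate within a factor of $1.439$. To our knowledge, the only previous hardness for these problems was inherited from TSP, where it is below $1.01$. Recent algorithms for both problems sample one path for each pair of endpoints, and may miss a $1/e$ fraction of the vertices. We show that this loss is unavoidable, and that correcting parities on the missed part causes a further loss. In particular, the factor $4/3$ that is widely expected for TSP is out of reach for these problems. For a single path, we show a result in the opposite direction. Any $\alpha$-approximation for TSP gives an $(\alpha+\epsilon)$-approximation even for the regret of a Hamiltonian $s$-$t$ path, that is, its length minus the distance between $s$ and $t$. This strengthens both Zenklusen's $1.5$-approximation and the reduction from Path TSP to TSP by Traub, Vygen, and Zenklusen.
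\end{abstract}

\section{Introduction}

An instance of the Metric Path Traveling Salesman Problem (Path TSP) consists of a finite metric space $(V,\ell)$ and two vertices $s,t\in V$, and asks for a shortest Hamiltonian $s$-$t$ path. For a long time, prescribing the endpoints seemed to make the problem harder than TSP. After a sequence of improvements that began with An, Kleinberg, and Shmoys~\cite{AKS}, Traub and Vygen~\cite{TV} obtained the factor $1.5+\epsilon$, and Zenklusen~\cite{Zen} reached the factor $1.5$ of Christofides' algorithm for TSP~\cite{Chr}. Traub, Vygen, and Zenklusen~\cite{TVZ} then showed that the two problems are equally well approximable, up to an arbitrarily small error. Their reduction also covers any constant number of paths.

Much less is known when the number of paths is part of the input. In \emph{Multi-Path TSP}, we are given pairs $(s_1,t_1),\ldots,(s_k,t_k)$, and we look for $s_i$-$t_i$ paths of minimum total length that together visit all vertices. In \emph{Ordered TSP}, we are given \emph{terminals} $d_1,\ldots,d_k$, and we look for a shortest Hamiltonian cycle that visits them in this cyclic order. By shortcutting, this is the special case of Multi-Path TSP with pairs $(d_1,d_2),\ldots,(d_k,d_1)$. Table~\ref{tab:prev} lists the published guarantees.

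\begin{table}[h]
\centering
\begin{tabular}{lll}
Reference & Ordered TSP & Multi-Path TSP\\ \toprule
B\"ockenhauer, Hromkovi\v{c}, Kneis, and Kupke~\cite{BHKK} & $2.5$ & \\
Armbruster, Mnich, and N\"agele~\cite{AMN} & $1.868$ & \\
B\"ohm, Friggstad, M\"omke, and Spoerhase~\cite{BFMS} & $1.868$ & $2.214$\\
Alimi and Ruderer~\cite{AR} & $1.791$ & $1.884$
\end{tabular}
\caption{Approximation guarantees (rounded up) for an unbounded number of paths.}
\label{tab:prev}
\end{table}

The last three results share their first step. They solve a linear program in which each vertex is fractionally distributed among the pairs, and then sample a path or a tree for each pair independently. A vertex may be missed with probability $1/e$, and the missed vertices are attached afterwards at an extra cost. No such loss occurs for a single path. This raises the question whether the loss comes from the rounding procedure or from the problem itself.

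\subsection{Further discussion on prior results and motivation}

Known lower bounds give no answer. As far as we know, the hardness results for Ordered TSP and Multi-Path TSP are those for TSP, for which the factor $123/122$ of Karpinski, Lampis, and Schmied~\cite{KLS} has since been raised to $111/110$~\cite{NRT}. For comparison, the integrality gap of the Held-Karp relaxation for TSP is conjectured to be $4/3$. It was thus conceivable that all of these problems admit a $4/3$-approximation.

There is a second way in which Path TSP could be harder than TSP. Every solution has length at least $\ell(s,t)$, so a more demanding measure of an $s$-$t$ path $P$ is its \emph{regret}, also called its excess,
\[
\reg(P)=\ell(P)-\ell(s,t)\enspace.
\]
Regret is the central quantity in algorithms for Orienteering~\cite{Blum}. Doubling the edges of a shortest spanning tree that are not on its $s$-$t$ path gives a $2$-approximation for the minimum regret of a Hamiltonian $s$-$t$ path. The guarantees stated in~\cite{Zen,TVZ} do not bound this ratio when $\ell(s,t)$ is close to the optimal length, and we are not aware of an earlier factor below $2$.

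\subsection{Our results}

Our main result is that the loss for many paths is inherent. Let
\[
\rho = 1+2e^{-1}-3e^{-5/3}+2e^{-2}=1.4398\ldots
\]

\begin{theorem}\label{thm:hard}
For every $\epsilon>0$, it is NP-hard to approximate Ordered TSP, and therefore Multi-Path TSP, within a factor of $\rho-\epsilon$.
\end{theorem}

The constant $\rho$ exceeds $1+1/e\approx1.368$, and the difference is the cost of parity correction. Unless $\mathrm{P}=\mathrm{NP}$, Theorem~\ref{thm:hard} shows that neither problem has a $4/3$-approximation. It also shows that the reduction of~\cite{TVZ} cannot be extended to many paths if TSP is approximable within any factor below $\rho$. However, $\rho$ is smaller than $1.5$, so the theorem does not decide whether Christofides' factor can be matched for many paths.

The proof combines two known ideas. As in Feige's hardness result for coverage problems~\cite{Feige}, we attach an independent partition to each label of a Label Cover instance. As in the work of Andrews and Zhang on disjoint paths~\cite{AZ}, we use a sparse random construction to make all unintended paths long. What is new is that we partition the edges of a $4$-regular graph into paths. This turns the coverage problem into a tour problem and lets us charge for parity correction.

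Our second result shows that for a single path, measuring regret does not make the problem harder.

\begin{theorem}\label{thm:regret}
Suppose that TSP has an efficient $\alpha$-approximation. Then, for every fixed $\epsilon>0$, one can efficiently compute a Hamiltonian $s$-$t$ path of regret at most $(\alpha+\epsilon)\cdot(\OPT-\ell(s,t))$, where $\OPT$ is the optimal value of Path TSP.
\end{theorem}

With the algorithm of Karlin, Klein, and Oveis Gharan~\cite{KKO}, which has $\alpha<1.5$, we obtain a path of length at most $1.5\cdot\OPT-0.5\cdot\ell(s,t)$. Apart from $\epsilon$, the theorem is best possible, since TSP is the case in which $t$ is a copy of $s$. The algorithm is a dynamic program over cuts that an optimal path crosses only a few times, in the spirit of~\cite{Blum,TV,Zen,TVZ}. Li~\cite{Li} recently used dynamic programming to reduce Path TSP to TSP in the asymmetric setting as well. As in~\cite{Blum}, our cuts are metric balls, but we use balls around many centers.

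\subsection{Organization of the paper}

Section~\ref{sec:approach} describes the reduction and derives Theorem~\ref{thm:hard} from three lemmas, which we prove in Section~\ref{sec:analysis}. Section~\ref{sec:dp} is independent of these and proves Theorem~\ref{thm:regret}.

\section{Our approach}\label{sec:approach}

We reduce from the following version of Label Cover. It is obtained from the PCP theorem~\cite{ALMSS} by applying parallel repetition~\cite{Raz} to the clause-variable game for 3SAT-5~\cite{Feige}.

\begin{theorem}[\cite{ALMSS,Raz,Feige}]\label{thm:lc}
For every $\delta>0$ there are finite sets $\Sigma_A,\Sigma_B$ and integers $\Delta_A,\Delta_B$ such that the following problem is NP-hard. We are given a bipartite graph on $A\cup B$, with all degrees equal to $\Delta_A$ in $A$ and to $\Delta_B$ in $B$, and a surjective map $\pi_{ab}\colon\Sigma_A\to\Sigma_B$ for each edge $ab$. Labels $\tau_a\in\Sigma_A$ and $\sigma_b\in\Sigma_B$ satisfy the edge $ab$ if $\pi_{ab}(\tau_a)=\sigma_b$. The task is to distinguish between
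\begin{enumerate}
\item \emph{yes-instances}, in which some labels satisfy all edges, and
\item \emph{no-instances}, in which any labels satisfy at most a $\delta$ fraction of the edges.
\end{enumerate}
\end{theorem}

Each pair of consecutive terminals will choose a label, and this choice determines a long path through many gadgets. If the labels are consistent, then these paths partition the gadgets. Otherwise, they behave like independent random paths and leave a $1/e$ fraction of the gadgets uncovered.

Fix a large integer $L$, set $\eta=1/L$, and apply Theorem~\ref{thm:lc} with $\delta=\eta$. Throughout the reduction, a \emph{constant} is a number that depends only on $L$. Let $\Gamma$ be a connected $4$-regular graph of girth at least $L^2+2L$, which exists by~\cite{ES}. We call its $n_\Gamma$ vertices \emph{hubs} and its $2n_\Gamma$ edges \emph{lanes}.

A \emph{random route system} of $\Gamma$ is obtained as follows. At each hub, independently, split the four lanes into two pairs, uniformly among the three ways to do so. Following these pairs decomposes $\Gamma$ into closed trails. Using any fixed rule, cut each closed trail into pieces of between $L$ and $2L$ lanes, which we call \emph{routes}. The routes partition the lanes, and by the girth of $\Gamma$ each of them is a path.

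Let $C$ and $N$ be constants to be chosen later. We call the elements of $A\times\{1,\ldots,N\}$ \emph{agents}.

\begin{definition}[random gadget]\label{def:gadget}
A \emph{random gadget} for $b\in B$ is a copy of $\Gamma$ together with the following independent random choices.
\begin{enumerate}
\item For each $\sigma\in\Sigma_B$, choose a random route system $\mathcal{R}_\sigma$.
\item For each $\sigma$ and each route $R\in\mathcal{R}_\sigma$, choose a uniformly random neighbor $a$ of $b$. Then, for each $\tau\in\pi_{ab}^{-1}(\sigma)$, choose a uniformly random $i\in\{1,\ldots,N\}$ and create an \emph{offer} of $R$ to the agent $(a,i)$ under the label $\tau$.
\end{enumerate}
\end{definition}

The reduction is given in Algorithm~\ref{alg:red}. We denote by $T=2n_\Gamma CN|B|$ the total number of lanes.

\begin{algorithm2e}[h]
\begin{enumerate}[label=\arabic*.,leftmargin=1em,rightmargin=2em]
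\item Number the agents lexicographically by $1,\ldots,k$. Create terminals $d_1,\ldots,d_k$, and let $d_{k+1}=d_1$.
\item For each $b\in B$, create $CN$ vertex-disjoint gadgets for $b$, as provided by Lemma~\ref{lem:gadgets} below. Subdivide each lane into $L$ edges of length $1/L$.
\item For each agent $j$ and each $\tau\in\Sigma_A$, let $R_1,\ldots,R_p$ be the routes offered to $j$ under $\tau$, ordered and oriented arbitrarily. Add new edges, called \emph{connectors}, that link $d_j,R_1,\ldots,R_p,d_{j+1}$ into a walk, the \emph{option} $\tau$ of $j$. Connectors at a terminal have length $L^2$, and all others have length $1$. (If $p=0$, the option is a single connector.)
\item Let $G$ be the resulting multigraph. Return its shortest path metric with terminals $d_1,\ldots,d_k$.
\end{enumerate}
\caption{Reduction from Label Cover to Ordered TSP}\label{alg:red}
\end{algorithm2e}

The graph $G$ is connected, because the maps $\pi_{ab}$ are surjective and so every gadget contains an offer. Solutions of the Ordered TSP instance correspond, by expanding and shortcutting, to closed walks in $G$ that visit all vertices and that are a concatenation of $d_j$-$d_{j+1}$ walks for $j=1,\ldots,k$. We call such a closed walk a \emph{tour}.

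A \emph{labeling} $f$ assigns a label in $\Sigma_A$ to every agent. An offer to $j$ under $\tau$ is \emph{accepted} if $f(j)=\tau$. For a hub $v$, let $u_v(f)$ be the number of lanes at $v$ that lie on no route with an accepted offer. The \emph{score} of a gadget $X$ is
\[
Y_X(f)=\sum_{\text{accepted offers in }X}(\text{number of lanes of the offered route})
\;+\sum_{\text{hubs $v$ of }X}\left\lceil\frac{u_v(f)}{2}\right\rceil\enspace.
\]
The first sum is the length spent on following options. The second estimates the length needed to visit the remaining lanes, where rounding up accounts for parity correction.

To measure how consistent $f$ is, let $p_a(\tau)$ be the fraction of the agents $(a,i)$ that have label $\tau$, and set
\[
\mu_b(\sigma)=\frac1{\Delta_B}\sum_{a\text{ neighbor of }b}\ \sum_{\tau\in\pi_{ab}^{-1}(\sigma)}p_a(\tau)\enspace,
\qquad
s_b(f)=\sum_{\sigma\in\Sigma_B}\mu_b(\sigma)^2\enspace.
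\]
Notice that $\mu_b$ is a probability distribution on $\Sigma_B$. Our first lemma says that inconsistent labelings have a high score.

\begin{lemma}\label{lem:expect}
Let $f$ be a labeling, and let $m_b(f)$ be the expected score of a random gadget for $b$. Then $m_b(f)\geq 2n_\Gamma\,(\rho-14s_b(f)-4\eta)$.
\end{lemma}

We also need that agents cannot gain from leaving their options. The \emph{incidence graph} $I$ is the multigraph whose nodes are the agents and the gadgets. It has one edge for each offer, joining its gadget to its agent, and one \emph{link} between any two cyclically consecutive agents. Let $K$ be a further constant and $D=2KL^2$. An agent is \emph{bad} if it receives more than $K$ offers, or if the nodes within distance $2D+1$ of it induce a subgraph of $I$ that contains a cycle. Two parallel edges count as a cycle.

\begin{lemma}\label{lem:gadgets}
There are constants $C,K,N$ for which one can deterministically compute, in polynomial time, $CN$ gadgets for each $b\in B$ such that
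\begin{enumerate}
\item\label{g:few} $2L^2k\leq\eta T$,
\item\label{g:typical} for every $b$ and every labeling $f$, the average score of the gadgets for $b$ is at least $m_b(f)-\eta$, and
\item\label{g:bad} at most $\eta^2T$ offers go to bad agents.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:decode}
For every tour $H$ with $\ell(H)\leq2T$ there is a labeling $f$ with $\ell(H)\geq\sum_XY_X(f)-17\eta T$, where the sum is over all gadgets.
\end{lemma}

These three lemmas imply our main result.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Consider a yes-instance with satisfying labels $\tau_a$ and $\sigma_b$, and let each agent $(a,i)$ follow its option $\tau_a$. In a gadget for $b$, every route of $\mathcal{R}_{\sigma_b}$ has exactly one accepted offer, and the routes of the other systems have none. Hence, the options form a tour that traverses each lane exactly once. It uses at most $T/L$ routes, and thus at most $\eta T$ connectors of length $1$. By Lemma~\ref{lem:gadgets}\,\ref{g:few}, its connectors at terminals have total length at most $\eta T$. Therefore, $\OPT\leq(1+2\eta)T$.

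Now consider a no-instance and any labeling $f$. Draw a label for each $a\in A$ from $p_a$ and for each $b\in B$ from $\mu_b$, all independently. The expected fraction of satisfied edges equals the average of $s_b(f)$ over $b\in B$, so this average is at most $\eta$. Lemma~\ref{lem:expect} and Lemma~\ref{lem:gadgets}\,\ref{g:typical} give
\[
\sum_XY_X(f)\geq(\rho-18\eta)T-\eta CN|B|\geq(\rho-19\eta)T\enspace.
\]
By Lemma~\ref{lem:decode} and $\rho<2$, we obtain $\OPT\geq(\rho-36\eta)T$. The ratio of the two bounds exceeds $\rho-\epsilon$ if $L$ is large enough.
\end{proof}

\section{Analysis of the reduction}\label{sec:analysis}

We start with the computation that determines the constant $\rho$.

\begin{proof}[Proof of Lemma~\ref{lem:expect}]
Given the route systems, a route of $\mathcal{R}_\sigma$ has $\mu_b(\sigma)$ accepted offers in expectation. As each system partitions the lanes, the first sum in the score has expectation $2n_\Gamma\sum_\sigma\mu_b(\sigma)=2n_\Gamma$.

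Call a route \emph{active} if it has an accepted offer. Given the route systems, routes are active independently, and each route of $\mathcal{R}_\sigma$ is active with the same probability $r_\sigma\leq\mu_b(\sigma)$. Thus,
\[
\lambda:=\sum_\sigma r_\sigma\leq1\enspace,\qquad\sum_\sigma r_\sigma^2\leq s_b(f)\enspace.
\]
Fix a hub $v$, and let $c_v$ be the probability that a random route system has a route ending at $v$. A system has at most $2n_\Gamma/L$ routes, and its closed trails are cut equally often. Hence, $\sum_vc_v\leq2\eta n_\Gamma$.

For a set $S$ of lanes at $v$, let $q_\sigma(S)$ be the probability that no active route of $\mathcal{R}_\sigma$ contains a lane of $S$. Since routes are paths, two lanes at $v$ lie on the same route only if they are paired at $v$, which has probability $1/3$. Paired lanes do lie on the same route if no route ends at $v$, and any three lanes at $v$ include one pair. Therefore,
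\begin{align*}
q_\sigma(S)&=1-r_\sigma&&\text{if }|S|=1\enspace,\\
q_\sigma(S)&\leq\tfrac13(1-r_\sigma)+\tfrac23(1-r_\sigma)^2&&\text{if }|S|=2\enspace,\\
(1-r_\sigma)^2-c_vr_\sigma\leq q_\sigma(S)&\leq(1-r_\sigma)^2&&\text{if }|S|=3\enspace.
\end{align*}
The three right-hand sides differ from $e^{-r_\sigma}$, $e^{-5r_\sigma/3}$, and $e^{-2r_\sigma}$, respectively, by at most $2r_\sigma^2$. The systems are independent, so $S$ is missed by all active routes with probability $q(S)=\prod_\sigma q_\sigma(S)$. Using $|\prod_ix_i-\prod_iy_i|\leq\sum_i|x_i-y_i|$ for numbers in $[0,1]$, we obtain for $|S|=1,2,3$, respectively,
\[
q(S)\geq e^{-\lambda}-2s_b(f)\enspace,\qquad
q(S)\leq e^{-5\lambda/3}+2s_b(f)\enspace,\qquad
q(S)\geq e^{-2\lambda}-2s_b(f)-c_v\enspace.
\]
One checks that $\lceil u/2\rceil\geq u-\binom u2+\binom u3$ for $u\in\{0,\ldots,4\}$. Moreover, $\E\binom{u_v(f)}{i}$ is the sum of $q(S)$ over the sets $S$ of size $i$. Hence,
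\[
\E\left\lceil\frac{u_v(f)}2\right\rceil\geq h(\lambda)-28s_b(f)-4c_v\enspace,
\quad\text{where }h(\lambda)=4e^{-\lambda}-6e^{-5\lambda/3}+4e^{-2\lambda}\enspace.
\]
With $z=e^{-\lambda/3}$, we have $h'(\lambda)=-2e^{-\lambda}(2-5z^2+4z^3)$. This is negative, because the minimum of $2-5z^2+4z^3$ on $[0,1]$ is $2-125/108$, attained at $z=5/6$. Thus, $h(\lambda)\geq h(1)=2(\rho-1)$. Summing over the $n_\Gamma$ hubs and adding $2n_\Gamma$ gives the claim.
\end{proof}

Next, we show that random gadgets have the required properties, and that they can be chosen deterministically.

\begin{proof}[Proof of Lemma~\ref{lem:gadgets}]
We choose $C$, $K$, and $N$ in this order. Observe that $k/T=|A|/(2n_\Gamma C|B|)=\Delta_B/(2n_\Gamma C\Delta_A)$ does not depend on $N$. In particular, \ref{g:few} holds for large $C$.

Fix $b$ and draw $CN$ independent random gadgets for it. Their scores lie between $0$ and a constant $Y_{\max}$ that does not depend on $C$ or $N$, and they depend only on the labels of $\Delta_BN$ agents. By Hoeffding's inequality and a union bound, \ref{g:typical} fails for $b$ with probability at most
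\[
|\Sigma_A|^{\Delta_BN}\exp\left(-2\eta^2CN/Y_{\max}^2\right)\enspace.
\]
We fix $C$ so that \ref{g:few} holds and this bound is at most $1/2$ for every $N$. From now on, we draw the gadgets for each $b$ conditioned on \ref{g:typical}, independently for different $b$. If a nonnegative random variable depends on the gadgets of only $p$ vertices of $B$, then this conditioning increases its expectation by a factor of at most $2^p$.

Consider an agent. Before conditioning, and given all routes and their chosen neighbors, there are $O(N)$ offers that could go to it, and each does so independently with probability $1/N$. Hence, even after conditioning, the number of offers it receives has second moment at most a constant $M$ that does not depend on $N$. The expected number of offers that go to agents with more than $K$ offers is then at most $kM/K$. We fix $K$ so that this is at most $\eta^2T/2$, which also fixes $D$.

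If an agent is bad because of a cycle, then it lies in a connected subgraph of $I$ that has $O(D)$ edges and contains a cycle. For large $N$, the links of such a subgraph split its agents into paths, which we call blocks. Suppose that it has $p$ gadgets and $p'$ blocks. After contracting the blocks, it is still connected and contains a cycle, so it has at least $p+p'$ offer edges. As the Label Cover instance has bounded degrees, there are $O(|A|\cdot N^{p+p'})$ ways to choose the gadgets and blocks. There are $O(1)$ ways to name each offer within its gadget, by $\sigma$, the index of its route, and $\tau$. Before conditioning, all named offers go to the prescribed agents with probability at most $N^{-(p+p')}$, and conditioning costs a factor of at most $2^p$. Thus, the expected number of agents that are bad because of a cycle is $O(|A|)$, with a constant that does not depend on $N$. Those among them with at most $K$ offers receive $O(K|A|)$ offers in expectation. Since $T$ is proportional to $|A|N$, we can fix $N$ so that this is at most $\eta^2T/2$.

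Altogether, the expected number of offers to bad agents is at most $\eta^2T$. For each $b$, the gadgets are drawn from a probability space of constant size, in which \ref{g:typical} can be checked by enumeration. The number of offers to bad agents is a sum of one term per agent, and each term depends on the gadgets of only constantly many vertices of $B$. The method of conditional expectations therefore finds gadgets satisfying \ref{g:bad} in polynomial time.
\end{proof}

To extract a labeling from a tour, we first show that a short path between consecutive terminals must follow an option.

\begin{lemma}\label{lem:follow}
Let $j$ be an agent that is not bad, and let $Q$ be a $d_j$-$d_{j+1}$ path in $G$ of length at most $D$. Then $Q$ arises from one option of $j$ by replacing some of its routes, possibly none, with paths of length at least $L^2$.
\end{lemma}

\begin{proof}
Say that a gadget \emph{owns} the edges of its lanes, and that an agent owns its connectors. The path $Q$ has at most $D$ connectors. The first one is owned by $j$ or by its cyclic predecessor, and the owners of two successive connectors are at distance at most $2$ in $I$. Hence, $Q$ lies in the subgraph $G'$ formed by the edges whose owners are within distance $2D$ of $j$.

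The nodes within distance $2D+1$ of $j$ induce a tree in $I$, which we root at $j$. For a node $X\neq j$ of this tree, let $G'_X$ be the part of $G'$ owned by $X$ and its descendants. An edge at a hub is owned either by the gadget of this hub or by an agent that is offered a route ending there. An edge at a terminal is owned by one of two linked agents. Consequently, $G'_X$ meets the rest of $G'$ only
\begin{enumerate}
\item in one terminal, if $X$ is joined to its parent by a link, and
\item in the two ends of the offered route, if $X$ is joined to its parent by an offer.
\end{enumerate}
As $Q$ is a path, it uses no edge of a part of the first kind. If it uses an edge of a part of the second kind, then it crosses this part from one end of the route to the other. If we replace each part $G'_X$, for $X$ a gadget adjacent to $j$, by a single edge, then the options of $j$ become internally disjoint $d_j$-$d_{j+1}$ paths. So $Q$ follows one option, and crosses $G'_X$ for each gadget $X$ on this option.

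Consider one of these crossings. If it stays within $X$, then it is either the offered route or, by the girth of $\Gamma$, has length at least $L^2$. Otherwise, it crosses $G'_{j'}$ for some child $j'$ of $X$, between the two ends of the route $R$ that $X$ offers to $j'$. Again regard the parts below $j'$ as single edges. The option of $j'$ that contains $R$ is split by the removal of $R$ into two pieces, and these are connected to each other only through the terminals of $j'$. Hence, the crossing contains a connector of length $L^2$.
\end{proof}

It remains to compare the length of a tour with the score.

\begin{proof}[Proof of Lemma~\ref{lem:decode}]
We view $H$ as a multiset of edges, in which all degrees are even. For each agent $j$, let $Q_j$ be a $d_j$-$d_{j+1}$ path contained in the part of $H$ from $d_j$ to $d_{j+1}$. If $j$ is not bad and $\ell(Q_j)\leq D$, let $f(j)$ be the label of the option given by Lemma~\ref{lem:follow}. Otherwise, choose $f(j)$ arbitrarily. An accepted offer is \emph{realized} if its agent is of the first type and its route is not replaced in $Q_j$.

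We count the accepted offers that are not realized. At most $\eta^2T$ of them go to bad agents. There are at most $2T/D$ agents with $\ell(Q_j)>D$, and those that are not bad receive at most $2TK/D=\eta^2T$ offers. Finally, at most $2T/L^2=2\eta^2T$ routes are replaced. Let $F$ be the multiset union of the routes of all realized offers. Then $F$ is contained in $H$. As routes have length at most $2L$,
\begin{equation}\label{eq:F}
\ell(F)\geq\sum_{\text{accepted offers}}(\text{number of lanes of the offered route})-8\eta T\enspace.
\end{equation}

Let $H'=H-F$, and call a hub \emph{regular} if no route in $F$ ends there. Since $F$ consists of at most $2T/L$ routes, at most $4\eta T$ hubs are not regular. The degree in $H'$ is even at all regular hubs and at all inner vertices of lanes. In particular, the multiplicities in $H'$ of the $L$ edges of a lane have the same parity, and we call the lane \emph{odd} or \emph{even} accordingly. An odd lane contributes at least $1$ to $\ell(H')$. A lane that is not used by $F$ is called \emph{missed}. Because $H$ is connected and visits all vertices, it omits at most one edge of any lane. Hence, a missed even lane contributes at least $2-2\eta$.

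Charge to each hub half of the contribution to $\ell(H')$ of each lane and each connector at this hub. Consider a regular hub $v$ with $u$ missed lanes, and notice that $u\geq u_v(f)$. Its charge is at least $u/2$. Suppose that $u$ is odd. Since $v$ has even degree in $H'$, either one of the missed lanes at $v$ is even, or some other lane or connector at $v$ is used an odd number of times. In both cases, the charge of $v$ is at least $u/2+1/2-\eta$. So every regular hub has charge at least $\lceil u_v(f)/2\rceil-\eta$. There are $T/2$ hubs, and $\lceil u_v(f)/2\rceil\leq2$ for each of them. Therefore,
\[
\ell(H')\geq\sum_v\left\lceil\frac{u_v(f)}2\right\rceil-\frac{\eta T}2-8\eta T\enspace.
\]
Adding this to~\eqref{eq:F} completes the proof.
\end{proof}

\section{Dynamic program to compute a path of small regret}\label{sec:dp}

We now return to a single path in a metric space $(V,\ell)$ with $n$ vertices. The idea is to split $V$ into sets in which the pieces of an optimal path are, on average, almost closed. Within each set, we can then use an algorithm for closed tours.

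A \emph{ball} is a set $B(p,r)=\{v\in V\mid\ell(p,v)\leq r\}$ with $p\in V$. A \emph{cell of order $h$} is an intersection of at most $h$ sets, each of which is a ball or the complement of a ball. There are $n^{O(h)}$ such cells. For a Hamiltonian $s$-$t$ path $P$ and $U\subseteq V$, the \emph{arcs} in $U$ are the maximal subpaths of $P$ within $U$, and the \emph{chord} of an arc is the distance between its two ends. A \emph{hierarchy} is a rooted binary tree of nonempty sets with root $V$, in which each inner node is the disjoint union of its two children.

\begin{lemma}\label{lem:hier}
For every $\eta\in(0,1]$ there are constants $h$ and $\kappa$ such that every Hamiltonian $s$-$t$ path $P$ has a hierarchy with the following properties.
\begin{enumerate}
\item Every set in the hierarchy is a cell of order $h$ and contains at most $\kappa$ arcs.
\item The arcs in the leaves have total length at most $(1+\eta)\reg(P)$.
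\item The chords of the arcs in the leaves sum to at most $\eta\reg(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We grow the hierarchy from the root by repeatedly \emph{cutting} a leaf $U$ at a family of concentric balls. This means splitting $U$ by the smallest ball, then splitting the outer part by the next ball, and so on, while skipping splits with an empty side. Each new set is the intersection of $U$ with at most one ball and one complement of a ball. We will use that an edge $e$ crosses $B(p,r)$ only for $r$ in an interval of length at most $\ell(e)$.

First, cut $V$ at all balls around $s$ that are crossed by at most $g=\lceil1/\eta\rceil$ edges of $P$. Each new set contains at most $1+2g$ arcs. For every $r\in[0,\ell(s,t))$, the ball $B(s,r)$ is crossed at least once. So the radii in this range with more than $g$ crossings have measure at most $\reg(P)/g$. Hence, the edges of $P$ between different leaves have total length at least $\ell(s,t)-\eta\reg(P)$, and the arcs in the leaves have total length $\Lambda_0\leq(1+\eta)\reg(P)$.

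We continue in phases, with $\eta'=\eta/4$. In a phase, every current leaf $U$ is treated as follows. Let $U$ contain $m$ arcs, of total length $\Lambda$, and let $p_1,\ldots,p_m$ be their first vertices. Call a ball \emph{thin} if it is crossed by at most $g'=\lceil m/\eta'\rceil$ edges of these arcs. Cut $U$ at all thin balls around $p_1$, then cut each part at all thin balls around $p_2$, and so on. Every new set is obtained from $U$ by intersecting with at most $2m$ thin balls or their complements, and so contains at most $m+2mg'$ arcs.

For each $i$, the radii of the balls around $p_i$ that are not thin have measure at most $\Lambda/g'\leq\eta'\Lambda/m$. The $i$th arc crosses every ball around $p_i$ whose radius is smaller than its chord. Thus, the edges of this arc that end up between different leaves have total length at least its chord minus $\eta'\Lambda/m$.

Let $\Lambda_j$ and $X_j$ be the total length and the total chord of the arcs in the leaves after $j$ phases. We have shown that $X_j\leq\Lambda_j-\Lambda_{j+1}+\eta'\Lambda_j$, and clearly $\Lambda_j\leq\Lambda_0$. Summing over $j=0,\ldots,\lceil1/\eta'\rceil-1$ shows that $X_j\leq2\eta'\Lambda_0\leq\eta\reg(P)$ for one of these indices. We stop after that many phases. As the number of phases is bounded in terms of $\eta$, so are the orders of the cells and their numbers of arcs.
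\end{proof}

The leaves are handled by the following known reduction to TSP (see~\cite{TVZ,ZSX}), whose short proof we include.

\begin{lemma}\label{lem:depots}
Let $\kappa$ and $\eta>0$ be fixed. Given $U\subseteq V$ and $a_1,\ldots,a_m\in U$ with $m\leq\kappa$, one can efficiently find closed walks in $U$ through $a_1,\ldots,a_m$, respectively, that together visit all of $U$ and whose total length is at most $\alpha+\eta$ times the minimum possible.
\end{lemma}

\begin{proof}
Let $z$ be the minimum, and let $F$ be a shortest spanning forest of $U$ in which each component contains some $a_i$. Then $\ell(F)\leq z$. Deleting all edges longer than $\eta\ell(F)/(2\alpha\kappa)$ splits $F$ into at most $\kappa+2\alpha\kappa/\eta$ pieces. An optimal solution forms a graph with even degrees and at most $\kappa$ components. As long as an edge of some piece joins two of these components, add two copies of it. This increases the length by at most $\eta z/\alpha$, and afterwards each component is a union of pieces. We enumerate all partitions of the pieces into classes that each contain some $a_i$, and apply the algorithm for TSP to each class. The best result has length at most $\alpha(z+\eta z/\alpha)$.
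\end{proof}

We are now ready to describe the dynamic program.

\begin{proof}[Proof of Theorem~\ref{thm:regret}]
Let $\eta>0$ be small, and take $h$ and $\kappa$ from Lemma~\ref{lem:hier}. A \emph{request} consists of a cell $U$ of order $h$ and pairs $(a_1,b_1),\ldots,(a_m,b_m)$ of vertices in $U$, where $1\leq m\leq\kappa$. A solution consists of $a_i$-$b_i$ walks in $U$ that together visit all of $U$. We process the requests by increasing $|U|$, and store for each the shortest among the following solutions.
\begin{enumerate}
\item Apply Lemma~\ref{lem:depots} to $U$ and $a_1,\ldots,a_m$, and append the edge $\{a_i,b_i\}$ to the $i$th closed walk.
\item For any two requests whose cells partition $U$, take their stored solutions. Concatenate these at most $2\kappa$ walks into $m$ walks with the required ends, joining consecutive walks by an edge, in any possible way.
\end{enumerate}
This takes polynomial time. We return the Hamiltonian $s$-$t$ path $W$ obtained by shortcutting the solution stored for $V$ and the pair $(s,t)$.

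Let $P$ be an optimal path with its hierarchy from Lemma~\ref{lem:hier}. Each set of the hierarchy defines a request, whose pairs are the ends of its arcs. Consider a leaf whose arcs have total length $\Lambda_U$ and total chord $X_U$. Closing each arc by an edge gives closed walks of total length $\Lambda_U+X_U$. So the first rule gives a solution of length at most $(\alpha+\eta)(\Lambda_U+X_U)+X_U$. For an inner node, the second rule can join the solutions of its children by the edges that $P$ uses between them. Let $\Lambda$ and $X$ be the sums of $\Lambda_U$ and $X_U$ over all leaves. By induction along the hierarchy,
\[
\ell(W)\leq\ell(P)-\Lambda+(\alpha+\eta)(\Lambda+X)+X\enspace.
\]
Subtracting $\ell(s,t)$ and using the bounds of Lemma~\ref{lem:hier}, we obtain
\[
\reg(W)\leq\bigl(1+(\alpha+\eta-1)(1+\eta)+(\alpha+\eta+1)\eta\bigr)\reg(P)\enspace,
\]
which is at most $(\alpha+\epsilon)\reg(P)$ for small enough $\eta$.
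\end{proof}

\section{Conclusions}

For a single path, prescribing the endpoints costs essentially nothing compared with TSP, even if only the regret is measured. For many paths, the choice of a path for each pair contains a coverage problem, and approximating within $1.439$ is NP-hard. Our lower bound is not tight for the instances we construct, since it charges only half a lane to each hub of wrong parity. We do not know whether a different gadget can raise it above $1.5$, or whether Ordered TSP has a $1.5$-approximation. Finally, the reduction relies on the prescribed pairs to enforce consistent labels, and so it gives no new hardness for TSP itself.

\end{document}
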